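\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,url}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Cl}{\mathrm{Cl}_D}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
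\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}

\title{Joint Linnik problems at arbitrary speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let the class group of discriminant $-D$ act on the CM points of a product of quaternionic varieties through $\fa\mapsto(\fa^{\nu_1},\dots,\fa^{\nu_r})$. We show that the orbits equidistribute whenever the pairs (algebra, exponent) are distinct, with no hypothesis on torsion in the class group. The error is $\exp(-c\log D/\log\log D)$, uniformly for levels up to $D^\eta$ and scales down to $D^{-\eta}$. All we need from the quadratic field is a supply of small split primes, which the recent zero-free half-plane for Dirichlet $L$-functions provides for every large discriminant.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Linnik \cite{Li} and Duke \cite{Du}, CM points of large discriminant $-D$ equidistribute on the modular curve, on the sphere, and on the other varieties attached to quaternion algebras over $\Q$. The class group $\Cl$ acts on all these sets of points at once. Michel and Venkatesh \cite{MV} conjectured that its diagonal orbits equidistribute in the product of two varieties coming from different algebras.

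Building on \cite{BB}, Blomer, Brumley and Radziwi\l\l\ \cite{BBR} proved equidistribution of the orbits $\{([\fa].x_1,[\fa]^\nu.x_2)\}$ for the speeds $\nu=1,2$. They assume that one factor is compact and that $L(s,\chi_{-D})$ has no zeros very close to $s=1$. The zero-free half-plane of \cite{OAI} has since made the second assumption automatic. Their error terms then become $(\log D)^{-\rho}$ for $\nu=1$ and $(\log\log D)^{-1/2}$ for $\nu=2$. They observe that other speeds could be treated given a bound $|\Cl[\nu]|\ll D^{\varepsilon}$ for a small enough $\varepsilon$. Such a bound is not known for any $\nu$ with an odd prime factor.

In this paper we treat all speeds by a different method, based on expansion in finite groups. It uses neither period formulae nor subconvexity, and it does not take Duke's theorem as an input. Here is an informal version of the result; the precise one is Theorem \ref{main}.

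\begin{theorem}\label{informal}
Let $Y_1,\dots,Y_r$ be attached to Eichler orders in quaternion algebras $\bB_1,\dots,\bB_r$ over $\Q$. Fix positive integers $\nu_i$ such that the pairs $(\bB_i,\nu_i)$ are distinct. For any CM points $x_i\in Y_i$ of discriminant $-D$, the orbit
\[
\{([\fa]^{\nu_1}.x_1,\dots,[\fa]^{\nu_r}.x_r):[\fa]\in\Cl\}
\]
equidistributes in $Y_1\times\dots\times Y_r$ with error $O(\exp(-c\log D/\log\log D))$. The levels of the $Y_i$ and the Lipschitz constant of the bounded test function may be as large as $D^\eta$.
\end{theorem}

Theorem \ref{main} is proved from published results under an explicit lower bound for the number of small split primes. The preprint \cite{OAI} is used only to verify that bound for all large $D$. Theorems \ref{informal}, \ref{powers} and \ref{ss} depend on it in this way.

Earlier dynamical results \cite{AES,Kh,ALMW} use the joinings theorem of \cite{EL} and two fixed split primes. Recently Kim \cite{Ki} used \cite{OAI} to prove the related mixing conjecture, in which two equal factors move at speed one. Assing and Blomer \cite{AB} carried the method of \cite{BBR} over to divisors on Shimura surfaces. All these arguments begin with equidistribution in the individual factors. For a speed with an odd prime factor, that starting point does not seem to have been known, even under the generalized Riemann hypothesis.

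One expects an error term $D^{-c}$. We do not prove this; see the end of Section \ref{strategy}.

\section{Two examples, background, and the main theorem}

We write $\mathrm{err}(D)=\exp(-c\log D/\log\log D)$, where $c>0$ depends only on the number of factors, the speeds, and the constant $A$ introduced below. The discriminant $-D$ need not be fundamental. We denote by $\mathcal O_D\subset E=\Q(\sqrt{-D})$ the corresponding order and put $\Cl=\mathrm{Pic}(\mathcal O_D)$.

\subsection{Powers of ideal classes}
Let $\tau_{[\fa]}\in Y_0(1)$ be the CM point of the class $[\fa]$. A Weyl sum over a coset of index $I$ in $\Cl$ is a sum of $I$ twisted periods. Subconvexity therefore gives equidistribution when $I$ is a small power of $D$ \cite{HM,HY}, and the Lindel\"of hypothesis would allow $I\le D^{1/4-\varepsilon}$. The subgroup $\Cl^\nu$ of $\nu$-th powers has index $|\Cl[\nu]|$. The Ellenberg--Venkatesh bound $D^{1/2-1/(2\nu)+\varepsilon}$ for this index \cite{EV} exceeds $D^{1/4}$ by a power once $\nu\geq3$. Nevertheless, we have the following.

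\begin{theorem}\label{powers}
Let $r\geq1$. For every bounded Lipschitz function $\varphi$ on $Y_0(1)^r$, and uniformly in the classes $[\mathfrak b_i]\in\Cl$,
\[
\frac1{|\Cl|}\sum_{[\fa]\in\Cl}\varphi(\tau_{[\fa\mathfrak b_1]},\tau_{[\fa^2\mathfrak b_2]},\dots,\tau_{[\fa^r\mathfrak b_r]})=\int\varphi\,d\mu_{Y_0(1)}^{\otimes r}+O_{\varphi}(\mathrm{err}(D)).
\]
In particular, for each fixed $\nu$, every coset of $\Cl^\nu$ equidistributes on the modular curve.
\end{theorem}

\subsection{Supersingular reduction at large primes}
For fixed primes and under splitting conditions, simultaneous supersingular reduction of CM curves is eventually surjective \cite{ALMW}. Our uniformity in the level gives an almost-all statement for primes of polynomial size.

\begin{theorem}\label{ss}
For each $r$ there is $\eta>0$ with the following property. Let $\ell_1,\dots,\ell_r$ be distinct primes with $(\frac{-D}{\ell_i})=-1$ and $\ell_1\cdots\ell_r\le D^\eta$, and fix a place of $\overline\Q$ above each. Among the $r$-tuples of supersingular elliptic curves over $\overline\F_{\ell_1},\dots,\overline\F_{\ell_r}$, all but a proportion $O(\mathrm{err}(D))$ are the reductions of a single curve with endomorphism ring $\mathcal O_D$.
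\end{theorem}

\subsection{The general setting}
For $1\le i\le r$ let $\OO_i\subset\bB_i$ be an Eichler order of reduced discriminant $N_i$. Put $\bG_i=\mathbf{PB}_i^\times$ and let $K_i$ be the image of $\widehat\OO_i^\times$ in $\bG_i(\A_f)$. The group $\bG_i(\R)$ acts by conjugation on
\[
\mathcal S_i=\{z\in\bB_i\otimes\R:z^2=-1\}.
\]
This is either the unit sphere or a pair of hyperbolic planes, which elements of negative norm interchange. Put
\[
Y_i=\bG_i(\Q)\backslash(\mathcal S_i\times\bG_i(\A_f)/K_i).
\]
Write $\bG,K,\mathcal S,Y,N$ for the products over $i$, and $\mu_Y$ for the invariant probability measure on $Y$. We give $\mathcal S$ the maximum $d$ of the metrics of curvature $\pm1$, and $Y$ the quotient metric. Different components are at infinite distance.

A CM point of discriminant $-D$ on $Y_i$ is a class $[z,g]$ with $z=\iota(\sqrt{-D})/\sqrt D$, where $\iota:E\to\bB_i$ is an embedding and $\iota^{-1}(g\widehat\OO_ig^{-1})=\mathcal O_D$. The group $\Cl=E^\times\backslash\widehat E^\times/\widehat{\mathcal O}_D^\times$ acts freely on these points by $t.[z,g]=[z,\iota(t)g]$. Given CM points $x_i\in Y_i$ and a coset $C\subset\Cl$, put
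\[
P_C(\varphi)=\frac1{|C|}\sum_{[\fa]\in C}\varphi([\fa]^{\nu_1}.x_1,\dots,[\fa]^{\nu_r}.x_r).
\]
For $A\geq1$, our hypothesis on the discriminant is
\begin{equation}\label{S}
\#\Big\{p\le X:\Big(\frac{-D}p\Big)=1\Big\}\geq X^{1/A}\qquad\text{for all }(\log D)^A\le X\le D.\tag{$\mathrm S_A$}
\end{equation}

\begin{theorem}\label{main}
Let $\nu_1,\dots,\nu_r$ be positive integers, $\nu=\max\nu_i$, and $A\geq1$. There are $\eta,c>0$, depending only on $r,\nu,A$, with the following property.

Suppose that $\bB_i\not\simeq\bB_j$ whenever $i\ne j$ and $\nu_i=\nu_j$. Let $-D$ satisfy \eqref{S}, let $N\le D^\eta$, and let $x_i\in Y_i$ be CM points of discriminant $-D$. Let $\mathcal F$ be the set of $D^\eta$-Lipschitz functions $\varphi:Y\to\C$ with $|\varphi|\le1$. Then
\[
\sup_{\varphi\in\mathcal F}|P_{\Cl}(\varphi)-\mu_Y(\varphi)|\ll_{r,\nu,A}\exp\Big(-\frac{c\log D}{\log\log D}\Big).
\]
More generally, for every subgroup $H\le\Cl$ of index at most $D^\eta$,
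\begin{equation}\label{maineq}
\frac1{[\Cl:H]}\sum_{C\in\Cl/H}\ \sup_{\varphi\in\mathcal F}|P_C(\varphi)-\mu_Y(\varphi)|\ll_{r,\nu,A}\exp\Big(-\frac{c\log D}{\log\log D}\Big).
\end{equation}
\end{theorem}

\begin{remarks}
(a) Let $\chi$ be the primitive character of $E$ and $0<\vartheta\le1/2$. Suppose $L(s,\chi)\neq0$ for $\Re s>1-\vartheta$, $|\Im s|\le D$. The explicit formula \cite[Ch.~19]{Da} gives
\[
\sum_{p\le X}\chi(p)\log p\ll_\vartheta X^{1-\vartheta}(\log D)^2\qquad(2\le X\le D),
\]
so \eqref{S} holds with $A=3/\vartheta$ for large $D$. By \cite[Theorem 1.1]{OAI}, no Dirichlet $L$-function vanishes in $\Re s>7/8$. Thus $A=24$ is admissible for \emph{every} large $D$.

Without \cite{OAI}, the density theorem \cite[Theorem 12.2]{Mo} gives \eqref{S}, with $A=A(\varepsilon)$, for all but $O(X^\varepsilon)$ fundamental discriminants up to $X$. This exceptional set is larger than the one in \cite{BBR}.

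(b) The setting of \cite{BBR} is $r=2$, $(\nu_1,\nu_2)\in\{(1,1),(1,2)\}$ and $H=\Cl$, with fixed maximal orders and fundamental discriminants. Our condition on the pairs $(\bB_i,\nu_i)$ cannot be dropped, since two equal factors with equal base points and speeds give an orbit inside a diagonal.

(c) By \eqref{maineq}, every single coset equidistributes when $[\Cl:H]\le\mathrm{err}(D)^{-1/2}$.

(d) Theorem \ref{powers} is the case $\bB_i=\mathrm{Mat}_2$, $\nu_i=i$. For Theorem \ref{ss}, take $\nu_i=1$ and a maximal order in the algebra ramified at $\ell_i$ and $\infty$. By Deuring's correspondence, the components of $Y_i$ are the supersingular curves, and the reduction map becomes the map sending $[\fa]$ to the component of $[\fa].x_i$, for suitable $x_i$; see \cite{ALMW}. Each component has area between $\pi/3$ and $4\pi$. Now let $\varphi$ be the indicator function of the components of $Y$ that the orbit misses.
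\end{remarks}

\subsection{Strategy and outline}\label{strategy}
Let $\mu$ be the measure on the orbit. It is invariant under a diagonal element $a_q$ at each split prime $q$. The point $\xi a_q$ is a Hecke neighbour of $\xi$, and a level structure modulo $q^\nu$ records which one. We show that for most $q$ in a certain range this neighbour is almost uniformly distributed, given the approximate position of $\xi$. Then $\mu$ is almost Hecke invariant, and hence almost uniform.

\medskip
-- \emph{Step 1: Section \ref{reduction}.} We average a test function over many translates at small split primes, truncate, and repeat. This reduces the theorem to a variance estimate that saves any fixed power of $q$.

\medskip
-- \emph{Step 2: Sections \ref{expansion}--\ref{returns}.} Two nearby points of the orbit that are again nearby after a translation determine an element of $\bG(\Q)$. We show that two typical such elements generate $(\SL_2(\Z/q^\nu)/\pm1)^r$ for most $q$. For this the orbit need only have $D^\varepsilon$ points in each factor, which is why torsion does no harm.

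\medskip
-- \emph{Step 3: Section \ref{variance}.} Expansion in this finite group turns generation into the variance estimate.

\medskip
Several ingredients have a history. Averaging a test function over symmetries of the measure is a device of Venkatesh \cite{Ve}, and Kim \cite{Ki} averages over all products of a growing set of split primes, as we do. Our count of collisions is in the spirit of Linnik's basic lemma and Gallagher's larger sieve \cite{Ga}. Section \ref{expansion} follows Bourgain and Gamburd \cite{BG}. Using recurrence at one place to gain invariance at another recalls Lindenstrauss's low entropy method \cite{Lin}, although no measure classification is used here.

The rate is limited by Step 1. At level $m\le D^{O(1)}$ we have one translate for each divisor of $m$, and there are at most $\exp(O(\log D/\log\log D))$ divisors.

\section{Reduction to a variance estimate}\label{reduction}

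Implied constants depend only on $r,\nu,A$ unless otherwise indicated. Put
\[
\varepsilon_0=(200Ar\nu^2)^{-1},\qquad C_0=10^4Ar\nu .
\]
The constant $\eta\in(0,\varepsilon_0]$ will be fixed in \eqref{eta}. We assume that $D$ is large in terms of $r,\nu,A,\eta$, since the theorem is trivial for bounded $D$. We write $\tr$ and $\nrd$ for reduced trace and norm, and $[g,h]=ghg^{-1}h^{-1}$.

\subsection{The adelic orbit}
Call a prime $p$ \emph{good} if $p\nmid6N$ and $(\frac{-D}p)=1$. By \eqref{S},
\begin{equation}\label{good}
\#\{p\le X:p\text{ good}\}\geq\tfrac12X^{1/A}\qquad((\log D)^{2A}\le X\le D).
\end{equation}
For good $p$ fix identifications $\OO_i\otimes\Z_p=\mathrm{Mat}_2(\Z_p)$ and $\mathcal O_D\otimes\Z_p=\Z_p\times\Z_p$. Let $\fp$ be the ideal given by the id\`ele $(p,1)$, and let $K_p=\PGL_2(\Z_p)^r$ be the $p$-component of $K$.

Write $x_i=[z_i^\circ,g_i^\circ]$, with embedding $\iota_i$. Every unital algebra embedding $\Z_p\times\Z_p\to\mathrm{Mat}_2(\Z_p)$ is conjugate to the diagonal one. Changing $g_i^\circ$ within $g_i^\circ K_i$, we may therefore assume that $(g_i^\circ)^{-1}\iota_i(t_1,t_2)g_i^\circ=\diag(t_1,t_2)$ at each good prime. In particular
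\[
\theta_i=(g_i^\circ)^{-1}\iota_i(\sqrt{-D})g_i^\circ\in\widehat\OO_i
\]
is diagonal at good primes.

We work on the space
\[
\mathcal X=\bG(\Q)\backslash(\mathcal S\times\bG(\A_f))\times\Cl/H,
\]
with points $\xi=[z,g;C]$. The group $K$ acts by right multiplication on $g$, with quotient $Y\times\Cl/H$. For good $p$ let $a_p=(\diag(p^{\nu_i},1))_i\in\bG(\Q_p)$ act by
\[
[z,g;C]a_p=[z,ga_p;\fp C].
\]
For a squarefree product $n$ of good primes, put $a_n=\prod_{p\mid n}a_p$, and let $K(n)$ be the kernel of $K\to\PGL_2(\Z/n^\nu)^r$. If $p\nmid n$, then $a_p^{-1}K(np)a_p\subset K(n)$.

Let $\mu$ be the image of the Haar probability measure on the compact group $E^\times\backslash\widehat E^\times$ under
\[
t\longmapsto[(z_i^\circ)_i,(\iota_i(t)^{\nu_i}g_i^\circ)_i;tH].
\]
It is invariant under every $a_p$. Any representative $(z,g)$ of a point in its support satisfies
\begin{equation}\label{omega}
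\sqrt D\,z_i\in\bB_i,\qquad\text{and this element equals } g_i\theta_ig_i^{-1}\text{ in }\bB_i\otimes\A_f.
\end{equation}

\subsection{Volumes, orbit sizes, and the cusp}
If $\bB_i$ is split, then $Y_i=Y_0(N_i)$. In that case the height of $y_i\in Y_i$ is the imaginary part of its image in the standard fundamental domain of $\SL_2(\Z)$. Otherwise its height is $1$. On $Y$ and $\mathcal X$, let $\hgt$ be the maximum of the heights of the components.

\begin{lemma}\label{ball}
For $0<\delta\le1/10$, the ball of radius $\delta$ about $y\in Y$ has $\mu_Y$-measure $\gg N^{-2}(\delta^2/\hgt(y))^r$.
\end{lemma}

\begin{proof}
By the mass and volume formulae for Eichler orders \cite{Vo}, $Y_i$ has area $O(N_i^2)$. It suffices to show that an order in $\bB_i$ has $O(\hgt(y))$ units of norm one moving the relevant point $z\in\mathcal S_i$ by at most $2\delta$. A definite order has at most $24$ units. For subgroups of $\SL_2(\Z)$ the bound is standard.

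In an indefinite division algebra there are no parabolic elements. Hyperbolic units have $|\tr|\geq3$, so they move every point by more than $1$. Hence neither the units in question nor their commutators are hyperbolic. Two elliptic elements with different fixed points have a hyperbolic commutator. So all these units fix one point, and there are at most six.
\end{proof}

The first part of the next lemma is the argument of \cite{EV}.

\begin{lemma}\label{size}
We have $|\Cl^{\nu_i}|\geq\frac12D^{1/(3\nu A)}$ and $\mu(\hgt>D^\eta)\ll D^{-\eta/(\nu A)}\log D$.
\end{lemma}

\begin{proof}
In an order of discriminant $-D'$, a class contains at most one primitive invertible ideal of norm less than $\sqrt{D'}/2$. Indeed, if $\fm,\fm'$ are two such ideals, a generator of $\fm\overline{\fm'}$ has norm less than $D'/4$. It is therefore rational, which forces $\fm=\fm'$. Applying this to the ideals $\fp^{\nu_i}$ with $p\le D^{1/(3\nu)}$ good, and using \eqref{good}, gives the first claim.

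For the second, let $\bB_i$ be split. The image of $x_i$ in $Y_0(1)$ has CM by an order of discriminant $-D'$ with $D'\mid D$. The image of $\mu$ is uniform on a coset $\Sigma$ of $\mathrm{Cl}_{D'}^{\nu_i}$. Let $\Sigma_0\subset\Sigma$ consist of the classes of height greater than $D^\eta$. Each contains a primitive ideal $\fm$ of norm less than $\sqrt{D'}/(2D^\eta)$.

For each good $p\le D^{\eta/\nu}$, at least one of $\fm\fp^{\nu_i}$ and $\fm\overline\fp^{\nu_i}$ is primitive. Choose such an ideal $\mathfrak n$. Its class lies in $\Sigma$ and determines $\mathfrak n$, since $\mathrm N\mathfrak n<\sqrt{D'}/2$. Given $\mathfrak n$, there are $O(\log D)$ choices of $p$, and each determines $\fm$. Thus $|\Sigma_0|D^{\eta/(\nu A)}\ll|\Sigma|\log D$.
\end{proof}

\subsection{The variance estimate}
Put
\[
Q=\exp\Big(\frac{\eta\log D}{\log\log D}\Big),\quad \mathcal P=\{p\text{ good}:p\le(\log D)^{3A}\},\quad\mathcal Q=\{q\text{ good}:Q^{1/(2A)}<q\le Q\}.
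\]
These two sets are disjoint. By \eqref{good}, $|\mathcal P|\geq\frac12(\log D)^3$ and $|\mathcal Q|\gg Q^{1/A}$. We write $\E_q$ for the average over $\mathcal Q$.

Let $L_q=\PGL_2(\Z/q^\nu)^r$, with normal subgroup $L_q^+=(\SL_2(\Z/q^\nu)/\pm1)^r$. Let $\mathcal V_q$ be the space of functions on $L_q$ with mean zero on each coset of $L_q^+$. We give it the $L^2$-norm of the uniform probability measure. The left regular representation $\rho_q$ of $L_q$ on $\mathcal V_q$ has no nonzero $L_q^+$-invariant vectors.

\begin{definition}
Let $n\le R$ be a squarefree product of primes in $\mathcal P$. An \emph{$(R,\Lambda)$-family of level $n$} is a collection of $K(nq)$-invariant functions $f_q:\mathcal X\to\C$, $q\in\mathcal Q$, with $|f_q|\le1$, such that the vectors
\[
\ff_q(\xi)=\big(u\mapsto f_q(\xi u)\big),\qquad u\in K(n)/K(nq)=L_q,
\]
lie in $\mathcal V_q$ and satisfy
\[
\|\ff_q(\xi)\|\le\Lambda,\qquad\|\ff_q([z,g;C])-\ff_q([z',g;C])\|\le R\,d(z,z').
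\]
\end{definition}

For $k\in K(n)$ we then have
\begin{equation}\label{equiv}
\ff_q(\xi k)=\rho_q(k)^{-1}\ff_q(\xi).
\end{equation}
If $m$ is a product of $\Omega$ distinct primes in $\mathcal P$, put
\[
\mathcal A_mf(\xi)=2^{-\Omega}\sum_{l\mid m}f(\xi a_l).
\]
Since $a_l$ commutes with $K_q$, the vector attached to $\mathcal A_mf_q$ is $\mathcal A_m\ff_q$. The following result is proved in Sections \ref{expansion}--\ref{variance}.

\begin{theorem}\label{var}
There is $\kappa\in(0,1)$, depending on $r,\nu,A$ but not on $\eta$, with the following property. Let $D^\eta\le R\le D^{\varepsilon_0}$ and $R^{-1/2}\le\Lambda\le1$. For every $(R,\Lambda)$-family of level $n$ there is a squarefree product $m$ of primes in $\mathcal P$, coprime to $n$, such that $mn\le R^{C_0}$ and
\[
\E_q\int\|\mathcal A_m\ff_q\|^2\,d\mu\le Q^{-4\kappa}\Lambda^2 .
\]
\end{theorem}

We now fix
\begin{equation}\label{eta}
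J=\lceil(2r\nu+2)/\kappa\rceil,\qquad\eta=\varepsilon_0C_0^{-J}.
\end{equation}

\subsection{Approximate Hecke invariance}
Let $\mathcal F_H$ be the set of functions $\varphi$ on $Y\times\Cl/H$ with $\varphi(\cdot,C)\in\mathcal F$ for all $C$. It is preserved by the operators
\[
T_q\varphi(\xi)=\int_{K_q}\varphi(\xi ka_q)\,dk,\qquad\mathcal T=\E_qT_q,
\]
where $dk$ is the Haar probability measure.

\begin{proposition}\label{hecke}
For $\varphi\in\mathcal F_H$ we have $\mu(\varphi)-\mu(\mathcal T\varphi)\ll Q^{-2\kappa}$.
\end{proposition}

\begin{proof}
Let $(f_q)$ be a family as in Theorem \ref{var}, and let $m$ be given by that theorem. Put $\Lambda'=Q^{-\kappa}\Lambda$ and
\[
f'_q(\xi)=\frac{\mathcal A_mf_q(\xi)}{\max(1,\|\mathcal A_m\ff_q(\xi)\|/\Lambda')}.
\]
The numerator is $K(nmq)$-invariant and the denominator is $K(nm)$-invariant. Thus $\ff_q'(\xi)$ is the nearest point to $\mathcal A_m\ff_q(\xi)$ in the closed ball of radius $\Lambda'$ in $\mathcal V_q$. Projection onto a ball in a Hilbert space is $1$-Lipschitz, so $(f_q')$ is an $(R^{C_0},\Lambda')$-family of level $nm$. Since $\mu(f_q)=\mu(\mathcal A_mf_q)$ and $|\mathcal A_mf_q|\le1$, Chebyshev's inequality gives
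\begin{equation}\label{step}
\E_q|\mu(f_q)-\mu(f'_q)|\le\E_q\,\mu\big(\|\mathcal A_m\ff_q\|>\Lambda'\big)\le Q^{-2\kappa}.
\end{equation}

Now start from $f_q(\xi)=\frac12(\varphi(\xi a_q)-T_q\varphi(\xi))$. The function $u\mapsto\varphi(\xi ua_q)$ on $L_q$ is right invariant under the diagonal subgroup, which meets every coset of $L_q^+$. Its mean on each coset is therefore $T_q\varphi(\xi)$. Hence $(f_q)$ is a $(D^\eta,1)$-family of level $1$. By $a_q$-invariance,
\[
2\,\E_q\mu(f_q)=\mu(\varphi)-\mu(\mathcal T\varphi).
\]

Apply the construction $J$ times. This is allowed, because $R$ stays at most $D^{\varepsilon_0}$ by \eqref{eta}, and $\Lambda\geq Q^{-J\kappa}\geq D^{-\eta/2}$ throughout. The last family is bounded pointwise by
\[
|L_q|^{1/2}Q^{-J\kappa}\le Q^{3r\nu/2-J\kappa}\le Q^{-2}.
\]
Summing \eqref{step}, we obtain $\E_q|\mu(f_q)|\le JQ^{-2\kappa}+Q^{-2}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
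Choose $\varphi_C\in\mathcal F$ for each coset $C$. After multiplying by constants of modulus one, we may assume $P_C(\varphi_C)-\mu_Y(\varphi_C)\geq0$. Put $\varphi(y,C)=\frac12(\varphi_C(y)-\mu_Y(\varphi_C))$. Then $\varphi\in\mathcal F_H$, and $2\mu(\varphi)$ is the average of these differences over $C$. So it suffices to bound $\mu(\varphi)$.

Apart from permuting the cosets, $T_q$ is the tensor product of the normalized Hecke operators of $\diag(q^{\nu_i},1)$ on the $Y_i$. Since $\nrd(\widehat\OO_i^\times)=\widehat\Z^\times$, the constants are the only characters in $L^2(Y_i)$. By the Jacquet--Langlands correspondence and \cite{KS}, the Satake parameters at $q$ on the remaining spectrum have modulus at most $q^{7/64}$. Hence, on functions of mean zero on $Y$, the tensor product has $L^2$-norm at most
\[
\max_i\,(\nu_i+1)q^{-\nu_i(1/2-7/64)}\le1/2.
\]
Let $M=\lceil\log D\rceil$ and $\psi=\mathcal T^M\varphi\in\mathcal F_H$. Then $\|\psi(\cdot,C)\|_2\le D^{-1/2}$ for every $C$.

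If $\hgt(y)\le D^\eta$, the ball of radius $D^{-2\eta}$ about $y$ has measure $\gg D^{-7r\eta}$ by Lemma \ref{ball}. Averaging over it gives
\[
|\psi(y,C)|\ll D^{-\eta}+D^{-1/2+4r\eta}\ll D^{-\eta}.
\]
Together with Lemma \ref{size}, this shows that $\mu(\psi)\ll Q^{-1}$. Applying Proposition \ref{hecke} $M$ times, we find
\[
\mu(\varphi)\ll Q^{-1}+Q^{-2\kappa}\log D\ll Q^{-\kappa}.
\]
This proves \eqref{maineq} with $c=\kappa\eta$. \qed

\section{Expansion modulo $q^\nu$}\label{expansion}

The following is a variant of the theorem of Bourgain and Gamburd \cite{BG}. We need it for arbitrary measures on $L_q^+$, so we include the proof. For a measure $\lambda$ we write $\rho(\lambda)=\sum_u\lambda(u)\rho(u)$.

\begin{proposition}\label{gap}
For $\alpha>0$ there is $\beta=\beta(\alpha,r,\nu)\in(0,1/2]$ such that the following holds for all large primes $q$. Let $\lambda$ be a probability measure on $L_q^+$ giving mass at most $q^{-\alpha}$ to every coset of every proper subgroup. Then $\|\rho(\lambda)\|\le q^{-\beta}$ for every unitary representation $\rho$ without nonzero invariant vectors.
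\end{proposition}

We use two published results.
\begin{enumerate}
\item[(H)] \cite[Key Proposition]{He}. If a symmetric generating set $W\ni1$ of $\SL_2(\F_q)$ has more than $q^\delta$ elements, then $W^j=\SL_2(\F_q)$ for some $j=O_\delta(1)$. Taking preimages gives the same for $\PSL_2(\F_q)$.
\item[(BSG)] The weighted Balog--Szemer\'edi--Gowers lemma \cite{BG,Ta}. Let $\sigma$ be a symmetric probability measure on a finite group. Suppose $\Theta\geq2$ and $\|\sigma*\sigma\|_2\geq\Theta^{-1}\|\sigma\|_2$, with norms taken for counting measure. Then there is a $\Theta^{O(1)}$-approximate subgroup $W$ with $|W|\le\Theta^{O(1)}\|\sigma\|_2^{-2}$ and $\sigma(uW)\geq\Theta^{-O(1)}$ for some $u$. In particular $1\in W=W^{-1}$ and $|W^j|\le\Theta^{O(j)}|W|$. The constants are absolute.
\end{enumerate}

\begin{lemma}\label{bounded}
Let $W\ni1$ be a symmetric generating set of $L_q^+$, where $q\geq5$. Suppose each of its $r$ projections to $\PSL_2(\F_q)$ has more than $q^\delta$ elements. Then $W^j=L_q^+$ for some $j=O_{\delta,r,\nu}(1)$.
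\end{lemma}

\begin{proof}
By (H), some $W^{j_0}$ with $j_0=O_\delta(1)$ surjects under each projection. The congruence filtrations give normal subgroups $L_q^+=F_0\supset\dots\supset F_{r\nu}=1$. Each quotient is $\PSL_2(\F_q)$ or $\mathfrak{sl}_2(\F_q)$, and $L_q^+$ acts on it by conjugation through one of the projections.

Suppose $W^j$ surjects onto $L_q^+/F_t$. By Schreier's lemma, $W^{2j+1}\cap F_t$ generates $F_t$, so it contains an element with nontrivial image $v\in F_t/F_{t+1}$. The image of $W^{2j+1+2j_0}\cap F_t$ then contains all conjugates of $v^{\pm1}$. We claim that every element of $F_t/F_{t+1}$ is a product of $O(1)$ such conjugates. The lemma follows by induction on $t$.

In the simple group $\PSL_2(\F_q)$, a nontrivial conjugacy class generates and has at least $q$ elements, so (H) applies. The representation $\mathfrak{sl}_2(\F_q)$ is irreducible, so there we may conjugate $v$ to have lower left entry $c_0\neq0$. If $v_x$ is the conjugate of $v$ by $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, then
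\[
v_{x+1}-v_x-v_1+v_0=\begin{pmatrix}0&-2c_0x\\0&0\end{pmatrix}.
\]
These elements fill a line, and three conjugates of the line span $\mathfrak{sl}_2(\F_q)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
Let $\check\lambda(u)=\lambda(u^{-1})$, and let $\sigma_t$ be the $2^t$-th convolution power of $\check\lambda*\lambda$. Each $\sigma_t$ is an average of translates of $\lambda$, so it satisfies the same bound on cosets. Let $\varepsilon>0$ be small in terms of $\alpha,r,\nu$. Since $q^{-3r\nu/2}\le\|\sigma_t\|_2\le1$, there is $t\le 2r\nu/\varepsilon$ with $\|\sigma_{t+1}\|_2\geq q^{-\varepsilon}\|\sigma_t\|_2$.

Apply (BSG) with $\Theta=q^\varepsilon$. For small $\varepsilon$ we have $\sigma_t(uW)>q^{-\alpha/2}$. So $W$ generates $L_q^+$ and meets more than $q^{\alpha/2}$ cosets of the kernel of each projection. Lemma \ref{bounded} gives $W^j=L_q^+$ with $j$ bounded independently of $\varepsilon$. Therefore, if $\varepsilon$ is small enough,
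\[
|L_q^+|\,\|\sigma_t\|_2^2\le q^{O(j\varepsilon)}\le q^{1/2}.
\]

Let $\rho$ be irreducible and nontrivial. In some factor, $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ has an eigenvalue $\zeta\ne1$. Conjugating by diagonal matrices gives the eigenvalues $\zeta^{x^2}$ for all units $x$, so $\dim\rho\geq(q-1)/2$. By Plancherel's formula,
\[
\|\rho(\lambda)\|^{2^{t+2}}=\|\rho(\sigma_t)\|^2\le\frac{|L_q^+|\,\|\sigma_t\|_2^2}{\dim\rho}\le q^{-1/3}.
\]
As $t$ is bounded, the proposition follows.
\end{proof}

\section{Returns of nearby points}\label{returns}

Throughout this section $R$ and $n$ are as in Theorem \ref{var}. Put
\[
\delta=R^{-2},\qquad V=R^{12r\nu},\qquad\Omega=\lceil250\log V/\log\log D\rceil .
\]

\subsection{Cells and collisions}
By Lemma \ref{ball}, a maximal $\delta$-separated subset of $\{y\in Y:\hgt(y)\le D^\eta\}$ has $O(R^{7r})$ points. Also $[K:K(n)]\le R^{3r\nu}$ and $[\Cl:H]\le R$. We can thus partition $\{\xi\in\mathcal X:\hgt(\xi)\le D^\eta\}$ into at most $V$ Borel sets, called \emph{cells}, each contained in a set
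\[
\{[z,bk;C]:d(z,w)\le\delta,\ k\in K(n)\}.
\]
We call $(w,b,C)$ the centre of the cell. For every $\xi$ in the cell we choose such a representation $\xi=[z_\xi,bk_\xi;C]$, measurably in $\xi$.

Let $\xi,\xi'\in\supp\mu$ lie in one cell, and let $p\in\mathcal P$, $p\nmid n$. We say that they \emph{collide at $p$} if, for some $i$, the reductions of $k_{\xi,i}$ and $k_{\xi',i}$ send one of the two coordinate axes of $\F_p^2$ to the same line.

\begin{lemma}\label{choice}
There is a product $m$ of $\Omega$ distinct primes in $\mathcal P$, coprime to $n$, with $mn\le R^{C_0}$ and the following property. The pairs that lie in a common cell and collide at $\Omega/48$ or more prime factors of $m$ have $\mu\otimes\mu$-measure at most $V^{-4}$.
\end{lemma}

\begin{proof}
By \eqref{omega}, the element $\omega_{\xi,i}=\sqrt Dz_{\xi,i}$ equals $b_ik_{\xi,i}\theta_ik_{\xi,i}^{-1}b_i^{-1}$. It lies in the order $\bB_i\cap b_i\widehat\OO_ib_i^{-1}$. Hence $\Delta_i=\nrd(\omega_{\xi,i}-\omega_{\xi',i})$ is an integer. If $d_i\le2\delta$ is the distance between $z_{\xi,i}$ and $z_{\xi',i}$, then
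\[
\Delta_i=2D(1-\cos d_i)\quad\text{or}\quad\Delta_i=2D(1-\cosh d_i).
\]
Thus $|\Delta_i|\le D$, and $\Delta_i=0$ only if $\xi,\xi'$ have the same image in $Y_i$. The class group acts freely, so by Lemma \ref{size} the pairs with some $\Delta_i=0$ have measure at most $2rD^{-1/(3\nu A)}$. This is at most $V^{-5}$, since $V^5\le D^{3/(10\nu A)}$.

Suppose the pair collides at $p$ in the $i$-th factor. As $\theta_i$ is diagonal at $p$, the matrices $k_{\xi,i}\theta_ik_{\xi,i}^{-1}$ and $k_{\xi',i}\theta_ik_{\xi',i}^{-1}$ share an eigenvector modulo $p$, with the same eigenvalue. So $p\mid\Delta_i$. A pair with all $\Delta_i\ne0$ therefore collides at $O(\log D)$ primes. These form a proportion at most $1/\log D$ of the primes in $\mathcal P$ not dividing $n$.

Choose $\Omega$ distinct primes uniformly from the latter set. For a pair with all $\Delta_i\neq0$, the probability of $\Omega/48$ or more collisions is at most
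\[
2^\Omega(\log D)^{-\Omega/48}\le(\log D)^{-\Omega/50}\le V^{-5}.
\]
Hence some choice gives total measure at most $2V^{-5}\le V^{-4}$. Finally,
\[
mn\le(\log D)^{3A\Omega}R\le V^{751A}R\le R^{C_0}.\qedhere
\]
\end{proof}

\subsection{Generation modulo $q^\nu$}
Fix this $m$, and let $s=\prod_{p\mid m}a_p^{e_p}$ with $e_p\in\{0,\pm1\}$. For cells $Z,Z'$ with centres $(w,b,C)$ and $(w',b',C')$, we call
\[
U=\{\xi\in\supp\mu:\xi\in Z,\ \xi s\in Z'\}
\]
a \emph{block}. For $\xi\in U$ we have two representatives of $\xi s$. Comparing them gives $\gamma_\xi\in\bG(\Q)$ with
\begin{equation}\label{gamma}
\gamma_\xi z_{\xi s}=z_\xi,\qquad\gamma_\xi=b\,k_\xi\, s\,k_{\xi s}^{-1}\,b'^{-1}\quad\text{in }\bG(\A_f).
\end{equation}
For $q\in\mathcal Q$, let $u_q(\xi)\in L_q$ be the image of $k_\xi k_{\xi s}^{-1}$. The block and $\gamma_\xi$ do not depend on $q$.

A quadruple $(\xi_1,\dots,\xi_4)\in U^4$ is \emph{separated} if there is a prime $p$ with $e_p\ne0$ at which no two of the $\xi_a$ collide and no two of the $\xi_as$ collide.

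\begin{lemma}\label{gen}
For any $\xi_1,\xi_2\in U$ we have $u_q(\xi_1)u_q(\xi_2)^{-1}\in L_q^+$. If $(\xi_1,\dots,\xi_4)$ is separated, then $u_q(\xi_1)u_q(\xi_2)^{-1}$ and $u_q(\xi_3)u_q(\xi_4)^{-1}$ generate $L_q^+$ for all but $O(\log D)$ primes $q\in\mathcal Q$.
\end{lemma}

\begin{proof}
Put $g=\gamma_{\xi_1}\gamma_{\xi_2}^{-1}$ and $h=\gamma_{\xi_3}\gamma_{\xi_4}^{-1}$. Since $s$ is trivial at $q$, the two elements in the statement are the reductions of the $q$-components of $b^{-1}gb$ and $b^{-1}hb$.

\emph{Norms and denominators.} By \eqref{gamma}, $g$ moves $w$ by at most $4\delta$. Any lift of $g_i$ to $\bB_i^\times$ therefore has positive norm. Again by \eqref{gamma}, this norm has even valuation at every prime. So it is a square, and we may take $g_i$ to have norm one. This proves the first assertion. We lift $h_i$ in the same way.

At primes where $s$ is trivial, $b_i^{-1}g_ib_i$ is a unit of the local order. If $e_p\ne0$, represent the $i$-th component of $s$ at $p$ by $s_i=\diag(p^{\nu_i},1)$ or $\diag(1,p^{\nu_i})$. Using lifts to $\mathrm{GL}_2(\Z_p)$, put $M_a=k_{\xi_a,i}\,s_i\,k_{\xi_as,i}^{-1}$. Then, with $*$ denoting the adjugate,
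\begin{equation}\label{local}
p^{\nu_i}b_i^{-1}g_ib_i\in\Z_p^\times M_1M_2^*,\qquad p^{\nu_i}b_i^{-1}h_ib_i\in\Z_p^\times M_3M_4^*.
\end{equation}
Thus $m^\nu g_i^{\pm1}$ and $m^\nu h_i^{\pm1}$ lie in one order. A word of length at most $240$ in $g_i^{\pm1},h_i^{\pm1}$ consequently has trace in $m^{-240\nu}\Z$. The trace is $O(1)$, because the word moves $w_i$ a bounded distance.

\emph{Non-vanishing over $\Q$.} Let $p$ be a separating prime. Modulo $p$, each $M_a$ has rank one, with image $\ell_a$ and kernel $\ell_a'$, say. The four lines $\ell_a$ are distinct, and so are the four lines $\ell'_a$. The adjugate $M_a^*$ has image $\ell'_a$ and kernel $\ell_a$. It follows that $M_1M_2^*$ is a nonzero multiple of the projection onto $\ell_1$ along $\ell_2$. Likewise $M_3M_4^*$ is a nonzero multiple of the projection onto $\ell_3$ along $\ell_4$.

Two $2\times2$ matrices $X,X'$ have a common eigenvector over the algebraic closure if and only if $\det(XX'-X'X)=0$. For matrices of determinant one, this determinant equals $2-\tr[X,X']$. Positive powers of our two reductions have no common eigenvector. So \eqref{local} gives
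\begin{equation}\label{nonzero}
v_p(\tr g_i)=-\nu_i,\qquad\tr[g_i^t,h_i^t]\ne2\quad(t\geq1).
\end{equation}

We claim that
\begin{equation}\label{distinct}
\big((\tr g_i)^2,\tr[g_i,h_i]\big)\ne\big((\tr g_j)^2,\tr[g_j,h_j]\big)\qquad(i\ne j).
\end{equation}
If $\nu_i\neq\nu_j$, this follows from the valuations in \eqref{nonzero}. In general, the pure quaternions $g_i-g_i^{-1}$ and $g_ih_i-h_ig_i$ anticommute, since their product has trace zero. Their squares are $(\tr g_i)^2-4$ and $\tr[g_i,h_i]-2$, which are nonzero by \eqref{nonzero}. Hence
\[
\bB_i\simeq\big((\tr g_i)^2-4,\ \tr[g_i,h_i]-2\big)_\Q .
\]
If $\nu_i=\nu_j$, then \eqref{distinct} follows from the hypothesis $\bB_i\not\simeq\bB_j$.

\emph{Reduction modulo $q$.} Consider the numbers $\tr[g_i^{60},h_i^{60}]-2$ and, for each $i<j$, a nonzero difference of corresponding coordinates in \eqref{distinct}. These are $O(1)$ nonzero rationals with numerators $O(m^{240\nu})\le D^{O(1)}$. Discard the $O(\log D)$ primes dividing these numerators, and let $q\in\mathcal Q$ be any other prime.

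By Dickson's theorem \cite[II.8.27]{Hu}, a proper subgroup of $\PSL_2(\F_q)$ is one of $A_4,S_4,A_5$, or has a subgroup of index at most two fixing a point of $\mathbb P^1(\overline\F_q)$. In either case its $60$-th powers have a common fixed point. As $\tr[g_i^{60},h_i^{60}]\not\equiv2\pmod q$, our group surjects onto each factor $\PSL_2(\F_q)$.

By Goursat's lemma, its image in a pair of factors is the full product or the graph of an automorphism. Automorphisms of $\PSL_2(\F_q)$ are conjugations by $\PGL_2(\F_q)$. They preserve squared traces and traces of commutators, so the choice of $q$ excludes a graph. A subgroup of a product of nonabelian finite simple groups that surjects onto each factor and each pair of factors is the whole product. Thus our group surjects onto $\PSL_2(\F_q)^r$.

Finally, for $q\geq5$ no proper subgroup of $\SL_2(\Z/q^\nu)$ surjects onto $\SL_2(\F_q)$ \cite[IV, \S3.4, Lemma 3]{Se}. So the reduction kernel in $\SL_2(\Z/q^\nu)/\pm1$ lies in the Frattini subgroup. The Frattini subgroup of a product of finite groups is the product of their Frattini subgroups. Hence our two elements generate $L_q^+$.
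\end{proof}

\section{Proof of Theorem \ref{var}}\label{variance}

Take $m$ from Lemma \ref{choice}. Opening the square and using the invariance of $\mu$, we have
\begin{equation}\label{open}
\E_q\int\|\mathcal A_m\ff_q\|^2d\mu=4^{-\Omega}\sum_{l,l'\mid m}I(a_l^{-1}a_{l'}),\qquad I(s)=\E_q\int\langle\ff_q(\xi),\ff_q(\xi s)\rangle\,d\mu(\xi).
\end{equation}
Trivially $|I(s)|\le\Lambda^2$. By Hoeffding's inequality, the pairs $(l,l')$ for which $s=a_l^{-1}a_{l'}$ has fewer than $\Omega/4$ nonzero exponents form a proportion at most $e^{-\Omega/8}\le Q^{-1}$. Fix an $s$ with at least $\Omega/4$ nonzero exponents.

\subsection{Most blocks expand}
Call a block $U$ \emph{heavy} if $\mu(U)\geq V^{-3}$, and let $\mu_U=\mu|_U/\mu(U)$. There are at most $V^2$ blocks. By Lemma \ref{size}, the complement of the heavy ones has measure at most
\[
V^{-1}+2\mu(\hgt>D^\eta)\ll Q^{-1}.
\]

If a quadruple is not separated, then one of the twelve pairs $(\xi_a,\xi_{a'})$, $(\xi_as,\xi_{a'}s)$ collides at $\Omega/48$ or more prime factors of $m$. On a heavy block we have $\mu(U)\,\mu_U^{\otimes2}\le V^3\mu^{\otimes2}|_{U\times U}$. Lemma \ref{choice} and the $s$-invariance of $\mu$ therefore give
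\[
\sum_{U\text{ heavy}}\mu(U)\,\mu_U^{\otimes4}(\text{not separated})\le12V^{-1}.
\]
Let $\pi(U,q)$ be the $\mu_U^{\otimes4}$-probability that the two elements in Lemma \ref{gen} fail to generate $L_q^+$. By that lemma,
\[
\E_q\sum_{U\text{ heavy}}\mu(U)\pi(U,q)\ll\frac1V+\frac{\log D}{|\mathcal Q|}\ll Q^{-1/(2A)}.
\]
Give a pair $(U,q)$ the weight $\mu(U)/|\mathcal Q|$. By Markov's inequality, $\pi(U,q)\le Q^{-1/(4A)}$ outside a set of pairs of total weight $O(Q^{-1/(4A)})$.

Consider a pair satisfying this bound, and let $\lambda$ be the image of $\mu_U$ under $u_q$. By Lemma \ref{gen}, $\lambda$ is supported on one coset $L_q^+u_0$. Let $F$ be a proper subgroup of $L_q^+$. Four elements of a coset $Fu$ have their quotients in $F$, so
\[
\lambda(Fu)^4\le\pi(U,q)\le q^{-1/(4A)}.
\]
Every left coset is a right coset of a conjugate subgroup. Thus Proposition \ref{gap}, with $\alpha=1/(16A)$, applies to the right translate of $\lambda$ by $u_0^{-1}$. It gives
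\begin{equation}\label{norm}
\|\rho_q(\lambda)\|\le q^{-\beta}\le Q^{-\beta/(2A)}
\end{equation}
on $\mathcal V_q$, where $\beta\le1/2$ depends only on $r,\nu,A$.

\subsection{End of the proof}
For a block with centres $(w,b,C)$ and $(w',b',C')$, put $v=\ff_q([w,b;C])$ and $v'=\ff_q([w',b';C'])$. By \eqref{equiv} and the Lipschitz bound, every $\xi\in U$ satisfies
\[
\|\ff_q(\xi)-\rho_q(k_\xi)^{-1}v\|\le R^{-1},\qquad\|\ff_q(\xi s)-\rho_q(k_{\xi s})^{-1}v'\|\le R^{-1}.
\]
Consequently
\[
\int\langle\ff_q(\xi),\ff_q(\xi s)\rangle\,d\mu_U(\xi)=\langle v,\rho_q(\lambda)v'\rangle+O(\Lambda R^{-1}).
\]
Here $\|v\|,\|v'\|\le\Lambda$ and $\Lambda R^{-1}\le\Lambda^2R^{-1/2}\le\Lambda^2Q^{-1}$. Using \eqref{norm} where it applies, and the trivial bound elsewhere, we obtain
\[
I(s)\ll\Lambda^2\big(Q^{-1}+Q^{-1/(4A)}+Q^{-\beta/(2A)}\big)\ll\Lambda^2Q^{-\beta/(2A)}.
\]
Inserting this into \eqref{open} proves Theorem \ref{var} with $\kappa=\beta/(10A)$. This value does not depend on $\eta$, as \eqref{eta} requires, and the proof of Theorem \ref{main} is complete. \qed

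\end{document}
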